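\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ICM}{\overline{\mathrm{Cl}}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
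\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[A logarithmic improvement of Minkowski's bound]{Ideal class monoids of totally real orders: A logarithmic improvement of Minkowski's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R54, 11H46, 11F72, 37A17}

\begin{abstract}
An elliptic term of the trace formula for $\mathrm{GL}_n(\Q)$ is a sum over the ideal class monoid of an order. By Minkowski's theorem, every ideal class of an order of discriminant $D$ has a representative of index $O(\sqrt D)$. Einsiedler, Lindenstrauss, Michel and Venkatesh showed that, for totally real fields of degree $n\ge3$, the implied constant can be made arbitrarily small outside a thin set of classes. Their method gives no rate. We improve the bound to $\sqrt D/(\log D)^{\lambda}$ for every $\lambda<n-2$. For cubic orders, and in every odd prime degree, only $O(X^\varepsilon)$ classes of discriminant at most $X$ are exceptional. In every degree $n\geq 3$, the exceptional classes of any single maximal or monogenic order in a primitive field carry at most a proportion $O(D^{-c})$ of its mass.
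\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $f\in\Z[x]$ be monic and irreducible of degree $n$. The conjugacy classes of integral matrices with characteristic polynomial $f$ form the ideal class monoid $\ICM(R)$ of the order $R=\Z[x]/(f)$. In the corresponding elliptic term of the trace formula, each class is weighted by a regulator. Up to an elementary factor, the total weight is $\sqrt{D_R}$ times the residue at $s=1$ of Yun's zeta function \cite{Yun}
\begin{equation}\label{eq:yun}
J_R(s)=\sum_{M\subset R^\vee}[R^\vee:M]^{-s}=\sum_{\fa\supset R}[\fa:R]^{-s}.
\end{equation}
Here $D_R$ is the absolute discriminant, $R^\vee$ is the trace dual, and $M,\fa$ are fractional $R$-ideals.

For cubic orders this total weight is now well understood. Deng and Espinosa \cite{DE1} used it to begin Beyond Endoscopy for $\mathrm{GL}_3(\Q)$. Lee \cite{Lee} proved the functional equation that they needed, using the description of $\ICM(R)$ in \cite{CHL}, and their $L$-function was identified with $J_R(s)/\zeta(s)$ in \cite{DE2}.

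This paper concerns the individual classes. The functional equation makes $\sqrt{D_R}$ the natural length of the series \eqref{eq:yun}, and by Minkowski's theorem every class has occurred in the series by that point. We show, for the totally real orders described below, that almost every class occurs earlier by a power of $\log D_R$.

\subsection{A brief review of Einsiedler, Lindenstrauss, Michel and Venkatesh's work}
The first occurrence of a class is measured by the following invariant.

\begin{definition}
Let $K$ be a totally real field of degree $n$ and let $I\subset K$ be a lattice of rank $n$. We write $[I]$ for its class modulo $K^\times$, $R_I=(I:I)$ for its multiplier ring, and $\Reg(I)$ for the regulator of $R_I$. We define
\[
\nu(I)=\min_{0\ne\xi\in I}\frac{|N_{K/\Q}(\xi)|}{\sqrt{\disc I}}.
\]
\end{definition}

If $I$ is a fractional $R$-ideal, then $\nu(I)\sqrt{D_R}$ is the least index $[\fa:R]$ of an ideal $\fa\supset R$ in $[I]$. If $I$ is invertible, it is also the least norm of an integral ideal in $[I^{-1}]$. Minkowski's bound is $\nu(I)\le n!/n^n$.

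For $n=2$ there are many classes with $\nu(I)\gg1$; see \cite[Theorem 1.5]{ELMV1}. For $n\ge3$, it is conjectured in \cite[Conjecture 1.3]{ELMV1}, following Cassels, Swinnerton-Dyer and Margulis, that $\nu(I)\to0$ as $D_{R_I}\to\infty$. The following result holds in this direction.

\begin{theorem}[{\cite[Theorem 1.4]{ELMV1}}]\label{thm:elmv}
Let $n\ge3$ and fix $c,\varepsilon>0$. The sum of $\Reg(I)$ over all classes in totally real fields of degree $n$ with $D_{R_I}\le X$ and $\nu(I)>c$ is $O_{c,\varepsilon}(X^\varepsilon)$.
\end{theorem}

Each class defines a compact orbit of the diagonal group on the space of lattices. The proof of Theorem \ref{thm:elmv} takes a weak limit of measures on these orbits and applies the measure classification of Einsiedler, Katok and Lindenstrauss \cite{EKL}. It requires $c$ to be fixed: if $c\to0$, the limit may lose its mass, or it may be Haar measure, and neither outcome is a contradiction. The equidistribution theorems for cubic and quartic packets in \cite{ELMV2} and \cite{OAI} also rest on measure rigidity.

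\subsection{Main Theorems: a logarithmic saving}
Our first result replaces the constant $c$ by a negative power of $\log X$, with the same bound on the exceptional set. It covers all classes, invertible or not, of all orders.

\begin{theorem}\label{thm:A}
Let $n\ge3$ be prime, let $0<\lambda<n-2$, and let $\varepsilon>0$. Then
\[
\sum_{\substack{[I]:\ D_{R_I}\le X\\ \nu(I)>(\log X)^{-\lambda}}}\Reg(I)\ll_{n,\lambda,\varepsilon}X^{\varepsilon},
\]
where $[I]$ runs over the classes of lattices in all totally real fields of degree $n$.
\end{theorem}

Our second result holds in every degree and treats one order at a time. A number field is \emph{primitive} if its only proper subfield is $\Q$.

\begin{theorem}\label{thm:B}
Let $n\ge3$ and $0<\lambda<n-2$. There is $c=c(n,\lambda)>0$ such that, for every maximal or monogenic order $R$ in a primitive totally real field of degree $n$,
\[
\sum_{\substack{[I]\in\ICM(R)\\ \nu(I)>(\log D_R)^{-\lambda}}}\Reg(I)\ll_{n,\lambda}D_R^{1/2-c}.
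\]
\end{theorem}

By the Brauer--Siegel theorem, the sum over all of $\ICM(R)$ is $\gg_\varepsilon D_R^{1/2-\varepsilon}$. Regulators in a fixed degree are bounded below. Hence we obtain the following statement about class groups.

\begin{corollary}
Let $n\geq 3$ and $0<\lambda<n-2$. Call an ideal class of a totally real field $K$ of degree $n$ exceptional if it contains no integral ideal of norm at most $\sqrt{D_K}/(\log D_K)^{\lambda}$.
\begin{enumerate}
\item If $n$ is prime, then only $O(X^\varepsilon)$ fields with $D_K\le X$ have an exceptional class.
\item If $K$ is primitive, then the proportion of exceptional classes is $O(D_K^{-c})$ for some $c=c(n,\lambda)>0$.
\end{enumerate}
\end{corollary}

We have not found a result of this kind in the literature with any explicit rate. We do not prove that the exceptional set is finite, and we do not know whether the exponent $n-2$ is optimal for ideal classes. For $n=3$ it agrees with the exponent above which Badziahin \cite{Bad} found sets of full dimension in Littlewood's problem. Our constants are not explicit.

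\subsection{The strategy of the proof}
Suppose that there are too many exceptional classes, and let $\mu$ be the invariant probability measure on their orbits. We do not take a limit of $\mu$. Instead we choose a scale $q=X^{o(1)}$ and take a limit of the logarithms to base $q$ of the measures of small boxes. In Section \ref{sec:exponents} this produces a local dimension $\delta_{ij}\in[0,1]$ for each root. Excursions into the cusp of logarithmic height do not affect these numbers.

Section \ref{sec:classification} examines the graph formed by the pairs $(i,j)$ with $\delta_{ij}>0$. If it is connected, Bourgain's projection theorem forces every $\delta_{ij}$ to equal $1$. This contradicts a bound for Haar measure proved in Section \ref{sec:haar}, which is the only place where $\lambda<n-2$ is needed. If the graph is disconnected and $n$ is prime, a closing lemma forces every $\delta_{ij}$ to vanish.

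Section \ref{sec:main} supplies the arithmetic. For Theorem \ref{thm:A}, the separation of compact orbits shows that the $\delta_{ij}$ cannot all vanish. For Theorem \ref{thm:B}, a bound for the coefficients of $J_R(s)$ shows that the graph is connected.

Several ideas are borrowed.
\begin{itemize}
\item Proposition \ref{prop:linear} and Lemma \ref{lem:heisenberg} are finite-scale forms of the product structure and the high entropy argument of Einsiedler and Katok \cite{EK}. An earlier effective result of this type, for the circle, is \cite{BLMV}.
\item Proposition \ref{prop:disconnected} takes the place of the low entropy argument of \cite{EKL}. Combining polynomial recurrence with integrality is in the spirit of \cite{EL}.
\item Section \ref{sec:haar} uses diagonal elements that commute with a root subgroup, as in \cite{KS}, and the thickening argument of \cite{KM}.
\item The passage from separation to entropy is from \cite{ELMV1}.
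\end{itemize}

\section{Notation and Preliminaries}
We fix $n\ge3$ and $0<\lambda<n-2$. Implied constants may depend on these and on other quantities declared to be fixed. An exponent written $O(1)$ depends only on $n$.

\begin{itemize}
\item The norm $\|\cdot\|$ of a vector or a matrix is the largest absolute value of an entry. The matrix units are $E_{ij}$.

\item Let $G=\mathrm{SL}_n(\R)$, $\Gamma=\mathrm{SL}_n(\Z)$ and $\cX=\Gamma\backslash G$, with Haar probability measure $m$. We identify $\Gamma g$ with the lattice $\Z^ng$ of row vectors.

\item Let $\fh=\{s\in\R^n:\sum s_i=0\}$, $a(s)=\diag(e^{s_i})$ and $A=a(\fh)$.

\item The height of $x\in\cX$ is $\hgt(x)=\max_{0\ne v\in x}\|v\|^{-1}\ge 1$. By reduction theory,
\begin{equation}\label{eq:reduction}
x=\Gamma g\quad\text{for some $g$ with }\|g^{\pm1}\|\ll\hgt(x)^n.
\end{equation}
Hence the injectivity radius at $x$ is $\gg\hgt(x)^{-2n}$. For a fixed bounded set $B\subset G$, the fibers of $B\to xB$ have $\ll\hgt(x)^{O(1)}$ elements. The set $\{\hgt\le H\}$ is covered by $\ll H^{O(1)}$ balls of any fixed radius.

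\item We choose one field $K$ in each isomorphism class and order its real embeddings $\iota=(\iota_1,\dots,\iota_n)$. For a lattice $I\subset K$, let $x_I\in\cX$ be $\iota(I)$ scaled to covolume one. Its stabilizer in $A$ is the group of totally positive units of $R_I$. Thus $x_IA$ is compact, of volume $\asymp\Reg(I)$. Distinct classes give distinct orbits. Since $A$ preserves the product of the coordinates,
\begin{equation}\label{eq:height}
\hgt(y)\le\nu(I)^{-1/n}\qquad\text{for all }y\in x_IA.
\end{equation}
\end{itemize}

We use three known results.

\begin{theorem}[{\cite[Theorem 2.2]{AM}}]\label{thm:rogers}
For a measurable set $\Omega\subset\R^n$, the set of lattices with no nonzero vector in $\Omega$ has Haar measure $O(1/\vol\Omega)$.
\end{theorem}

\begin{theorem}[{Exponential mixing; see \cite[Section 2.4]{KM}}]\label{thm:mixing}
There are $\kappa_0>0$ and an $L^2$-Sobolev norm $\|\cdot\|_{\mathrm{Sob}}$ such that, for $\varphi,\psi\in C_c^\infty(\cX)$ and $s\in\fh$,
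\[
\int\varphi(x)\psi(xa(s))\,dm=\int\varphi\,dm\int\psi\,dm+O\big(e^{-\kappa_0\|s\|}\|\varphi\|_{\mathrm{Sob}}\|\psi\|_{\mathrm{Sob}}\big).
\]
\end{theorem}

\begin{theorem}[{Bourgain \cite{Bou}, in the form of \cite[Theorem 1]{He}}]\label{thm:projection}
Let $0<\sigma<2$ and $\kappa>0$. There is $\epsilon>0$ such that the following holds for all large $q$. Let $\Pi\subset q^{-1}\Z^2$ and $\Theta\subset q^{-1}\Z$ be nonempty subsets of fixed bounded sets, with $|\Pi|\ge q^{\sigma-\epsilon}$. Suppose that every ball of radius $\rho\ge q^{-1}$ contains at most a proportion $q^\epsilon\rho^\kappa$ of $\Pi$, and likewise for $\Theta$. Then there is $x\in\Theta$ such that, for every $\Pi'\subset\Pi$ with $|\Pi'|\ge q^{-\epsilon}|\Pi|$, at least $q^{\sigma/2+\epsilon}$ intervals of length $q^{-1}$ are needed to cover $\{z-xy:(y,z)\in\Pi'\}$.
\end{theorem}

\section{Haar measure of orbits of logarithmic height}\label{sec:haar}
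In this section $T$ is large and $H=T^{\lambda/n}$. The letter $c$ denotes positive constants depending only on $n$ and $\lambda$.

\begin{proposition}\label{prop:haar}
We have
\[
m\{x\in\cX:\hgt(xa(s))\le H\text{ for all }s\in\fh\text{ with }\|s\|\le T\}\le e^{-cT}.
\]
\end{proposition}

The proof gives up the directions of $\fh$ one at a time. In exchange for each direction, the forbidden region is enlarged by a factor of nearly $T$.

Fix $\theta<1$ such that $\kappa=\theta(n-2)-\lambda>0$, and put $r=\lceil T^\theta\rceil$ and $b=r^2$. For $z=(z_2,\dots,z_{n-1})$, let $u(z)=1+\sum_jz_jE_{1j}$. For $1\le k\le n-1$, let $\fh_k=\{s\in\fh:s_1=\dots=s_k\}$. Let $\cZ_k$ be the collection of sets $Z\ni0$ consisting of $r^{k-1}$ integral vectors $z$ with $\|z\|\le b$ and $z_j=0$ for $j>k$. For $Z\in\cZ_k$, define
\[
\cS_k(Z)=\{x:\hgt(xa(s)u(z))\le2^kH\text{ for all }z\in Z,\ s\in\fh_k,\ \|s\|\le2^{-k}T\}.
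\]
The set in Proposition \ref{prop:haar} lies in $\cS_1(\{0\})$. Hence the proposition follows from the next two lemmas.

\begin{lemma}
For $1\le k\le n-2$ and $Z\in\cZ_k$, we have
\[
m(\cS_k(Z))\le e^{-cT}+e^{o(T)}\max_{Z'\in\cZ_{k+1}}m(\cS_{k+1}(Z')).
\]
\end{lemma}

\begin{proof}
Put $F=\cS_k(Z)$, $u_*(\xi)=1+\xi E_{1,k+1}$ and $J=\lfloor2^{-k-1}T/\log b\rfloor$. For $x\in\cX$, let $F_x=\{\xi\in[0,1):xu_*(\xi)\in F\}$. Consider the tree of $b$-adic subintervals of $[0,1)$. Call $\xi\in F_x$ \emph{good} if it lies in an interval of some depth $j<J$ that has at least $r$ children meeting $F_x$. The other points of $F_x$ are covered by $r^J$ intervals of length $b^{-J}$, so they have measure at most $r^{-J}\le e^{-cT}$.

Let $\xi$ be good at depth $j$, and put $y=xu_*(\xi)$. Let $s^{(j)}\in\fh_k$ be the orthogonal projection to $\fh$ of $(j+1)(\log b)e_{k+1}$. Then $\|s^{(j)}\|\le2^{-k-1}T$, and $a(s^{(j)})^{-1}u_*(\xi')a(s^{(j)})=u_*(b^{j+1}\xi')$ for all $\xi'$. Choose $r$ children meeting $F_x$, including the one that contains $\xi$. They give a set $W\ni0$ of $r$ integers in $[-b,b]$, and numbers $|\epsilon_w|<1$, such that
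\[
ya(s^{(j)})u_*(w+\epsilon_w)\in Fa(s^{(j)})\qquad(w\in W).
\]
The elements $u_*(\cdot)$ commute with $a(\fh_{k+1})$ and with every $u(z)$. Removing $u_*(\epsilon_w)$ changes a height by a factor of at most $2$. Therefore $ya(s^{(j)})\in\cS_{k+1}(Z\times W)$, where $W$ supplies the coordinate $z_{k+1}$.

By Fubini's theorem, $F$ is contained, up to measure $e^{-cT}$, in the union of the sets $\cS_{k+1}(Z\times W)a(s^{(j)})^{-1}$. The number of pairs $(j,W)$ is at most $T(2b+1)^r=e^{o(T)}$, because $\theta<1$.
\end{proof}

\begin{lemma}
For $Z\in\cZ_{n-1}$, we have $m(\cS_{n-1}(Z))\le e^{-cT}$.
\end{lemma}

\begin{proof}
For $0\le i\le3$, let $Y_i=\{y:\hgt(yu(z))\le2^{n+i}H\text{ for all }z\in Z\}$. Since $\|z\|\le T^2$, we have $Y_ig\subset Y_{i+1}$ for $i\le 2$ whenever $\|g-1\|\le T^{-5}$.

Put $\eta=(2^{n+3}H)^{-1}$. A lattice in $Y_3$ has no nonzero vector in any of the sets $\{v:\|vu(z)\|<\eta\}$ with $z\in Z$. Now
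\[
vu(z)=(v_1,\ v_2+z_2v_1,\ \dots,\ v_{n-1}+z_{n-1}v_1,\ v_n),
\]
so a vector with $|v_1|>\eta/2$ lies in at most $5^{n-2}$ of these sets. Their union therefore has volume $\gg r^{n-2}H^{-n}\ge T^\kappa$. Theorem \ref{thm:rogers} gives $m(Y_3)\ll T^{-\kappa}$.

Let $\rho=T^{-3n}$, and let $u'(w)=1+\sum_{i<n}w_iE_{in}$ for $w\in\R^{n-1}$. Let $M=\lceil T^{C}\rceil$ for a large constant $C$. Let $a_*\in a(\fh_{n-1})$ be the element with $a_*^{-1}u'(w)a_*=u'(Mw)$. We claim that
\begin{equation}\label{eq:onestep}
\vol\{w\in[-\rho,\rho]^{n-1}:yu'(w)a_*\in Y_1\}\ll T^{-\kappa}\rho^{n-1}\qquad(y\in Y_0).
\end{equation}
Let $p$ range over the elements within $\rho$ of $1$ in the parabolic subgroup $\{p:p_{in}=0\text{ for }i<n\}$. Since $0\in Z$, we have $\hgt(y)\ll H$, so the map $(w,p)\mapsto yu'(w)p$ is injective. Also $a_*^{-1}pa_*=1+O(\rho)$, so $yu'(w)a_*\in Y_1$ implies $yu'(w)pa_*\in Y_2$. By convolution at scale $\rho$, choose a smooth majorant $\varphi$ of the indicator function of the image of this map, with $\int\varphi\,dm\ll\rho^{n^2-1}$. Likewise choose $\psi$ with $1_{Y_2}\le\psi\le1_{Y_3}$. Both have Sobolev norm $\ll\rho^{-O(1)}$. For large $C$, Theorem \ref{thm:mixing} gives $\int\varphi(x)\psi(xa_*)\,dm\ll\rho^{n^2-1}T^{-\kappa}$. This proves \eqref{eq:onestep}.

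Now fix $x\in\cX$ and subdivide $[0,\rho]^{n-1}$ into $M$-adic cubes. Call a cube \emph{alive} if it contains a point $w_0$ with $xu'(w_0)\in\cS_{n-1}(Z)$. Let $J=\lfloor2^{1-n}T/\log M\rfloor$. For an alive cube of depth $j<J$, the point $y=xu'(w_0)a_*^j$ lies in $Y_0$. If $w_0+M^{-j}w$ lies in an alive child, then $\|w\|\le\rho$ and $yu'(w)a_*\in Y_1$. By \eqref{eq:onestep}, at most a proportion $T^{-\kappa/2}$ of the children are alive. Fubini's theorem now gives $m(\cS_{n-1}(Z))\le T^{-\kappa J/2}\le e^{-cT}$.
\end{proof}

\section{Exponents of a sequence of invariant measures}\label{sec:exponents}
\begin{definition}
A sequence of pairs $(\mu,q)$ is \emph{low} if $q\to\infty$ and each $\mu$ is an $A$-invariant probability measure on $\cX$ supported in $\{\hgt\le H\}$, where $H=(\log q)^{\lambda/n}$.
\end{definition}

In this section and the next we fix a low sequence and suppress its index. The symbol $o(1)$ refers to the limit along the sequence.

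\subsection{Boxes}
Let $\cC$ be the cone of real $n\times n$ matrices $t$ with $t_{ii}=0$ and $t_{ik}\le t_{ij}+t_{jk}$ for all $i,j,k$. We order it entrywise. It is closed under the entrywise maximum $t\vee t'$. We write $|t|=\sum t_{ij}$, and we use the following elements of $\cC$.
\begin{itemize}
\item The matrix $\one$ has all off-diagonal entries equal to $1$.
\item For $s\in\R^n$, the matrix $\partial s$ has entries $s_i-s_j$.
\item For $\Sigma\subset\{1,\dots,n\}$, the matrix $t^\Sigma$ has $(i,j)$-entry $1$ if exactly one of $i,j$ lies in $\Sigma$, and $0$ otherwise.
\item With $s^*=(1,2,\dots,n)$, we put $t^*=0\vee(-\partial s^*)$. Then $2t^*+\partial s^*\ge\one$.
\end{itemize}
The triangle inequality gives, for $t\in\cC$ and any $j$,
\begin{equation}\label{eq:potential}
\partial s\le t\quad\text{if }s_k=t_{kj}\text{ for all $k$, with equality in the $j$-th column.}
\end{equation}

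The norm $\|g\|_t=n\max_{i,j}|g_{ij}|q^{t_{ij}}$ on matrices is submultiplicative. For fixed $C\ge2n$, define
\[
B_C(t)=\{g\in G:\|g\|_t<C,\ \|g^{-1}\|_t<C\},\qquad B(t)=B_{2n}(t),\qquad B^+(t)=B_{4n^2}(t).
\]
These sets are symmetric and decrease as $t$ increases. They satisfy $B_C(t)B_{C'}(t)\subset B_{CC'}(t)$ and $B_C(t)\cap B_C(t')=B_C(t\vee t')$. If $a_s\in A$ is proportional to $\diag(q^{s_i})$, then
\begin{equation}\label{eq:shift}
a_s^{-1}B_C(t)a_s=B_C(t+\partial s).
\end{equation}
By \eqref{eq:potential} and \eqref{eq:shift}, every box is conjugate under $A$ to a box with $t\ge0$, which lies in a fixed bounded set. Since $\supp\mu$ is $A$-invariant, it follows that
\begin{equation}\label{eq:multiplicity}
\text{for $x\in\supp\mu$, the fibers of $B_C(t)\to xB_C(t)$ have $\ll H^{O(1)}$ elements.}
\end{equation}

Let $U(t)=\{g\in G:\|g^{\pm1}-1\|_t<1/10\}$, so that $U(t)^4\subset B(t)$. Both $U(t)$ and $B_C(t)$ have Haar measure $\asymp q^{-|t|}$. To see this we may assume $t\ge0$. For the lower bound, use all matrix entries but the last diagonal one as coordinates near $1$. For the upper bound, note that the Haar measure of a subset of $G$ is proportional to the Lebesgue measure of the cone joining it to $0$.

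Call $P\subset G$ \emph{$t$-small} if $P^{-1}P\subset B(t)$. If $t\le t'$, a maximal disjoint family of sets $gU(t')$ with $g\in B_C(t)$ has $O(q^{|t'|-|t|})$ members. The corresponding sets $gU(t')^2$ are $t'$-small, so
\begin{equation}\label{eq:cover}
B_C(t)\text{ is covered by $O(q^{|t'|-|t|})$ sets that are $t'$-small.}
\end{equation}

\begin{definition}
For $x\in\supp\mu$, put $d_t(x)=-\log_q\mu(xB(t))$ and $h(t)=\int d_t\,d\mu$.
\end{definition}

By \eqref{eq:shift}, we have $d_t(x)=d_{t+\partial s}(xa_s)$ and $h(t)=h(t+\partial s)$.

\begin{lemma}\label{lem:entropy}
We have $\int q^{d_t}\,d\mu\ll H^{O(1)}q^{|t|}$. Moreover, the inequalities
\begin{align}
0\le d_{t'}-d_t&\le|t'|-|t|+o(1)&&(t\le t'),\label{eq:lipschitz}\\
d_{t\vee t'}+d_{t''}&\le d_t+d_{t'}+o(1)&&(t''\le t,\ t''\le t')\label{eq:submodular}
\end{align}
hold outside sets of $\mu$-measure $o(1)$. They also hold with $h$ in place of $d$. All these estimates are uniform in $t,t',t''\in\cC$.
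\end{lemma}

\begin{proof}
If $P$ is $t$-small, then $yP\subset xB(t)$ for every $x\in yP$, and hence
\begin{equation}\label{eq:small}
\int_{yP}\frac{d\mu(x)}{\mu(xB(t))}\le1.
\end{equation}
For the first assertion we may assume $t\ge0$. By \eqref{eq:cover}, the support of $\mu$ is then covered by $\ll H^{O(1)}q^{|t|}$ such sets $yP$, as required. Similarly, Fubini's theorem gives, for $t\le t'$,
\begin{equation}\label{eq:doubling}
\int\frac{\mu(xB_C(t))}{\mu(xB(t'))}\,d\mu(x)=\int\!\!\int_{yB_C(t)}\frac{d\mu(x)}{\mu(xB(t'))}\,d\mu(y)\ll q^{|t'|-|t|}.
\end{equation}
Next, for $t''\le t,t'$ and $C=8n^3$, we claim that
\begin{equation}\label{eq:four}
\int\frac{\mu(xB(t))\,\mu(xB(t'))}{\mu(xB(t\vee t'))\,\mu(xB_C(t''))}\,d\mu(x)\ll H^{O(1)}.
\end{equation}
Write the numerator as an integral over $y\in xB(t)$ and $z\in xB(t')$. Then $z\in yB^+(t'')\subset xB_C(t'')$. Thus the left-hand side is at most
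\[
\int\frac{1}{\mu(yB^+(t''))}\int_{yB^+(t'')}\int_{yB(t)\cap zB(t')}\frac{d\mu(x)}{\mu(xB(t\vee t'))}\,d\mu(z)\,d\mu(y).
\]
By \eqref{eq:multiplicity}, the set $yB(t)\cap zB(t')$ is covered by $\ll H^{O(1)}$ sets $x'B^+(t\vee t')$, one for each element of $B^+(t'')$ carrying $y$ to $z$. So the inner integral is $\ll H^{O(1)}$ by \eqref{eq:cover} and \eqref{eq:small}. This proves \eqref{eq:four}.

Since $H=q^{o(1)}$, the remaining assertions follow from \eqref{eq:doubling} and \eqref{eq:four}, by Markov's inequality for $d$ and by Jensen's inequality for $h$.
\end{proof}

\subsection{Linearization}
Let $\cC_\Z$ be the set of integral points of $\cC$. We regard $(d_t)_{t\in\cC_\Z}$ as a random vector on $(\cX,\mu)$. By Lemma \ref{lem:entropy}, each coordinate is uniformly integrable along the sequence. After passing to a subsequence, the vector converges in law to a random function $\mathbf d:\cC_\Z\to\R$, and $h(t)\to\E\,\mathbf d(t)$.

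Almost surely $\mathbf d(0)=0$, and $\mathbf d$ satisfies \eqref{eq:lipschitz} and \eqref{eq:submodular} with no error term. Its law is invariant under the shifts $t\mapsto t+\partial s$ for $s\in\Z^n$. For a matrix $\delta=(\delta_{ij})_{i\ne j}$, write $\ell_\delta(t)=\sum_{i\ne j}\delta_{ij}t_{ij}$.

\begin{proposition}\label{prop:linear}
There is a random matrix $\delta$ with entries in $[0,1]$ such that $\ell_\delta(\partial s)=0$ for all $s$, and
\[
\lim_{L\to\infty}\E\,\big|L^{-1}\mathbf d(Lt)-\ell_\delta(t)\big|=0\qquad(t\in\cC_\Z).
\]
\end{proposition}

\begin{proof}
Fix $i\ne j$, and put $\Delta(t)=\mathbf d(t+E_{ij})-\mathbf d(t)\in[0,1]$ when $t$ and $t+E_{ij}$ lie in $\cC_\Z$. If also $t'\in\cC_\Z$ satisfies $t\le t'$ and $t'_{ij}=t_{ij}$, then $t'+E_{ij}=t'\vee(t+E_{ij})$. So \eqref{eq:submodular} gives
\begin{equation}\label{eq:monotone}
\Delta(t')\le\Delta(t).
\end{equation}
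For an integer $k\ge1$, both $w_k=k(\one-E_{ij})$ and $w_k+E_{ij}$ lie in $\cC_\Z$. By \eqref{eq:monotone}, $\Delta(w_k+\partial s)$ decreases with $k$. Its limit depends on $s\in\Z^n$ only through $s_i-s_j$. Indeed, if $s'$ has the same difference, then $w_k+\partial s\le w_{k'}+\partial s'$ for large $k'$, and conversely. Denote the limit by $\phi_{ij}(s_i-s_j)$. By shift invariance,
\[
\epsilon_k=\max_{i\ne j}\E\big[\Delta(w_k+\partial s)-\phi_{ij}(s_i-s_j)\big]
\]
is independent of $s$, and $\epsilon_k\to0$ by dominated convergence.

Suppose that $t\in\cC_\Z$ and $t-w_k\in\cC$. By \eqref{eq:potential}, there is $s\in\Z^n$ with $s_i-s_j=t_{ij}$ and $w_k+\partial s\le t\le w_{k'}+\partial s$ for large $k'$. Hence
\begin{equation}\label{eq:increment}
\E\,|\Delta(t)-\phi_{ij}(t_{ij})|\le\epsilon_k.
\end{equation}

Now let $t\in\cC_\Z$ with $t\ge0$, and put $k'=2k+\|t\|$. Walk from $k'\one$ to $k'\one+Lt$ by increasing one entry by $1$ at a time, passing through the points $k'\one+lt$ for $0\le l\le L$. Each point of this path has the form $k'\one+lt+t'$ with $0\le t'\le t$. The off-diagonal entries of $k'\one+t'-w_k$ lie between $k'-k$ and $2(k'-k)$, so this matrix is in $\cC$. Thus \eqref{eq:increment} applies to each of the $L|t|$ steps. Using \eqref{eq:lipschitz} at the two ends, we get
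\[
\E\,\Big|\mathbf d(Lt)-\sum_{i\ne j}\ \sum_{0\le u<Lt_{ij}}\phi_{ij}(u)\Big|\le L|t|\epsilon_k+O(k').
\]
The sequence $(\phi_{ij}(u))_{u\in\Z}$ is bounded and stationary. By Birkhoff's theorem, its averages converge almost surely and in $L^1$ to a limit $\delta_{ij}$. This limit is unchanged by every shift of $\mathbf d$. Letting $L\to\infty$ and then $k\to\infty$ proves the limit formula for $t\ge0$.

The pairs $(\mathbf d(Lt+L\partial s),\delta)$ and $(\mathbf d(Lt),\delta)$ have the same law. Hence $L^{-1}\mathbf d(Lt+L\partial s)\to\ell_\delta(t)$ in $L^1$ for $t\ge0$. Taking $t$ to be a large multiple of $\one$, so that $t+\partial s\ge0$, shows that $\ell_\delta(\partial s)=0$. The general case now follows from \eqref{eq:potential}.
\end{proof}

\begin{definition}
An \emph{exponent} of the low sequence is a point in the support of the law of $\delta$.
\end{definition}

From now on $\delta$ denotes a fixed exponent, and $\ell=\ell_\delta$.

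\begin{lemma}\label{lem:realize}
After passing to a subsequence and replacing each $q$ by a positive integral power of itself, there are sets $E\subset\supp\mu$ with $\mu(E)=q^{-o(1)}$ such that
\begin{equation}\label{eq:regular}
\mu(xB_C(t))=q^{-\ell(t)+o(1)}\quad\text{uniformly for }x\in E,
\end{equation}
for every fixed rational $t\in\cC$ and every fixed $C\ge2n$.
\end{lemma}

\begin{proof}
Given $k\ge2n$, let $\cC_k$ be the finite set of $t\in\cC$ with $\|t\|\le k$ and $k!\,t$ integral. By Proposition \ref{prop:linear}, there is a multiple $L$ of $k!$ for which the open condition
\[
|L^{-1}\mathbf d(Lt)-\ell(t)|<1/k\quad\text{for all }t\in\cC_k
\]
has positive probability. Far enough along the sequence, the same condition on $d_{Lt}(x)$ holds on a set whose $\mu$-measure is bounded below. By \eqref{eq:doubling}, we may also require that $\mu(xB_k(Lt))\le q\,\mu(xB(Lt))$ for all $t\in\cC_k$. Choose a term of the sequence, with $q\ge k$, for which the resulting set $E$ has measure at least $1/q$. Replace $q$ by $q^L$, which turns $B_C(Lt)$ into $B_C(t)$. Now let $k\to\infty$.
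\end{proof}

The new sequence is still low. Let $\tilde E\subset G$ be the preimage of $E$, and let $\tilde\mu$ be the $\Gamma$-invariant lift of $\mu$. By \eqref{eq:multiplicity}, the estimate \eqref{eq:regular} also holds for $\tilde\mu(gB_C(t))$ with $g\in\tilde E$. Taking maximal disjoint families of boxes with centers in $E$ or $\tilde E$, we obtain the following for fixed rational $t\le t'$ in $\cC$.
\begin{enumerate}
\item[(C1)] The set $E$ is covered by $q^{\ell(t)+o(1)}$ sets $xB^+(t)$ with $x\in E$.
\item[(C2)] For any $g\in G$, the set $\tilde E\cap gB_C(t)$ is covered by at most $q^{\ell(t')-\ell(t)+o(1)}$ left translates of $B^+(t')$.
\end{enumerate}

\section{Classification of exponents}\label{sec:classification}
We say that $\delta$ is \emph{connected} if $\ell(t^\Sigma)>0$ for every proper nonempty subset $\Sigma\subset\{1,\dots,n\}$. We work with the sets $E$ of Lemma \ref{lem:realize}.

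\subsection{The case where $\delta$ is connected}
\begin{lemma}\label{lem:heisenberg}
Let $i,j,k$ be distinct. If $\delta_{ij}>0$ and $0<\delta_{jk}+\delta_{ik}<2$, then $\delta_{ik}>\delta_{jk}$.
\end{lemma}

\begin{proof}
To simplify notation, let $(i,j,k)=(1,2,3)$ and $(\alpha,\beta,\gamma)=(\delta_{12},\delta_{23},\delta_{13})$. For rational $a,b,c\in[0,1]$ with $c\le a+b$, let $t(a,b,c)\in\cC$ have $t_{12}=a$, $t_{23}=b$, $t_{13}=c$, and all other off-diagonal entries $1$. Put $t^0=t(0,0,0)$. By (C1), there is $g\in\tilde E$ with
\begin{equation}\label{eq:heavy}
\tilde\mu\big(\tilde E\cap gB^+(t^0)\big)\ge q^{-\ell(t^0)-o(1)}.
\end{equation}

The diagonal entries of an element $p\in B^+(t^0)$ have absolute value $\asymp1$. Attach to $p$ the bounded coordinates
\[
(x,y,z)=(p_{12}/p_{22},\ p_{23}/p_{33},\ p_{13}/p_{33}).
\]
Then $p\in(1+xE_{12}+yE_{23}+zE_{13})B_{O(1)}(\one)$. Multiplying these unipotent matrices, we see that $p^{-1}p'\in B_{O(1)}(t(a,b,c))$ is equivalent, up to the implied constants, to
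\begin{equation}\label{eq:cells}
|x'-x|\ll q^{-a},\qquad|y'-y|\ll q^{-b},\qquad|z'-z-x(y'-y)|\ll q^{-c}.
\end{equation}

Round to $q^{-1}\Z^3$ the coordinates of those $p\in B^+(t^0)$ with $gp\in\tilde E$, and call the resulting set $S$. By \eqref{eq:heavy} and \eqref{eq:regular} with $t=\one$, we have $|S|\ge q^{\alpha+\beta+\gamma-o(1)}$. Let $\Theta$ and $\Pi$ be the projections of $S$ to the $x$-axis and to the $(y,z)$-plane. Applying (C2) and \eqref{eq:cells} to three pairs of matrices gives the following.
\begin{itemize}
\item From $t(a,0,0)\le t(1,0,0)$: an interval of length $q^{-a}$ contains at most $q^{\alpha(1-a)+o(1)}$ points of $\Theta$.
\item From $t(0,b,b)\le t(0,1,1)$: a ball of radius $q^{-b}$ contains at most $q^{(\beta+\gamma)(1-b)+o(1)}$ points of $\Pi$.
\item From $t^0\le t(1,0,1)$: the set $\{(x,z-xy):(x,y,z)\in S\}$ is covered by $q^{\alpha+\gamma+o(1)}$ squares of side $q^{-1}$.
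\end{itemize}
By monotonicity, the first two bounds hold uniformly for real $a,b\in[0,1]$.

Since $S\subset\Theta\times\Pi$, we get $|\Theta|=q^{\alpha+o(1)}$ and $|\Pi|=q^{\beta+\gamma+o(1)}$. Moreover, there are $q^{\alpha-o(1)}$ points $x\in\Theta$ whose fiber $S_x\subset\Pi$ has at least $q^{-o(1)}|\Pi|$ elements. By the third bound, for at least half of them the set $\{z-xy:(y,z)\in S_x\}$ is covered by $q^{\gamma+o(1)}$ intervals of length $q^{-1}$.

Apply Theorem \ref{thm:projection} to $\Pi$ and to this subset of $\Theta$, with $\sigma=\beta+\gamma$ and $\kappa=\min(\alpha,\sigma)$. It gives $\gamma>(\beta+\gamma)/2$.
\end{proof}

\begin{proposition}\label{prop:connected}
No exponent of a low sequence is connected.
\end{proposition}

\begin{proof}
Suppose that $\delta$ is connected. The relation $\ell(\partial s)=0$, with $s$ the indicator function of $\Sigma$, gives
\[
\sum_{j\in\Sigma,\ k\notin\Sigma}\delta_{jk}=\tfrac12\ell(t^\Sigma)>0
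\]
for every proper nonempty $\Sigma$. Fix $i$ and let $\Sigma=\{i\}\cup\{j:\delta_{ij}>0\}$. If $\Sigma$ were proper, there would be $j\in\Sigma\setminus\{i\}$ and $k\notin\Sigma$ with $\delta_{jk}>0=\delta_{ik}$, contrary to Lemma \ref{lem:heisenberg}. So every $\delta_{ij}$ is positive. If $\delta_{ik}+\delta_{jk}<2$ for distinct $i,j,k$, the lemma gives both $\delta_{ik}>\delta_{jk}$ and $\delta_{jk}>\delta_{ik}$. Hence every $\delta_{ij}$ equals $1$, that is, $\ell(t)=|t|$.

By \eqref{eq:regular}, a maximal disjoint family of sets $xB(\one)$ with $x\in E$ has $q^{|\one|-o(1)}$ members. By \eqref{eq:multiplicity}, each has Haar measure at least $q^{-|\one|-o(1)}$. Therefore $m(EB(\one))\ge q^{-o(1)}$.

Put $T=\frac12\log q$. For $\|s\|\le T$ we have $a(s)^{-1}B(\one)a(s)\subset B(0)$. So $\hgt(ya(s))\ll H$ for all $y\in EB(\one)$. Proposition \ref{prop:haar}, applied with some $\lambda'\in(\lambda,n-2)$, gives $m(EB(\one))\le q^{-c/2}$. This is a contradiction.
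\end{proof}

\subsection{The case where $\delta$ is not connected}
\begin{proposition}\label{prop:disconnected}
If $n$ is prime, then the only exponent of a low sequence is $\delta=0$.
\end{proposition}

\begin{proof}
Suppose that $\delta\ne0$, so that $2\ell(t^*)\ge\ell(\one)>0$. By Proposition \ref{prop:connected}, we have $\ell(t^\Sigma)=0$ for some proper nonempty $\Sigma$. Let $P=\sum_{i\in\Sigma}E_{ii}-(|\Sigma|/n)\cdot1$ and $a=a_{s^*}$. Fix a large integer $M$. Below, the exponents $O(1)$ do not depend on $M$.

\vspace{0.5em}\noindent
\textbf{Part 1: Many elements of $\Gamma$ almost commute with a conjugate of $P$.}
We have $\ell(Mt^\Sigma)=\ell(Mt^\Sigma-\partial s^*)=0$. By (C1) and \eqref{eq:shift}, there are $x_1,x_2\in\supp\mu$ and $E'\subset E$ with $\mu(E')=q^{-o(1)}$ such that
\[
E'\subset x_1B^+(Mt^\Sigma),\qquad E'a\subset x_2B^+(Mt^\Sigma).
\]
Write $x_i=\Gamma g_i$ as in \eqref{eq:reduction}. Each $y\in E'$ has the form $\Gamma g_1p$, where $g_1pa=\gamma g_2p'$ for some $\gamma\in\Gamma$ and $p,p'\in B^+(Mt^\Sigma)$. If $\Gamma g_1p_1$ and $\Gamma g_1p_2$ give the same $\gamma$, then
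\[
p_1^{-1}p_2\in B_{O(1)}(0)\cap aB_{O(1)}(0)a^{-1}=B_{O(1)}(t^*).
\]
By \eqref{eq:regular}, at least $q^{\ell(t^*)-o(1)}$ distinct elements $\gamma$ occur. Fix one of them, $\gamma_0$, and let $\mathcal B$ be the set of all the products $\gamma\gamma_0^{-1}$.

Elements of $B^+(Mt^\Sigma)$ are bounded and commute with $P$ up to $O(q^{-M})$, while $a$ commutes with $P$. Hence
\begin{equation}\label{eq:almost}
\|\beta\|\le q^{O(1)},\qquad\|[g_1^{-1}\beta g_1,P]\|\le q^{O(1)-M}\qquad(\beta\in\mathcal B),
\end{equation}
where $[\ ,\ ]$ is the additive commutator.

\vspace{0.5em}\noindent
\textbf{Part 2: Every $\beta\in\mathcal B\setminus\{1\}$ generates a field of degree $n$.}
Such a $\beta$ is not scalar, since $n$ is odd. If its minimal polynomial is irreducible, then its degree divides $n$ and so equals $n$. Otherwise, evaluating a nonconstant proper monic factor at $\beta$ gives an integral matrix $N$ of rank $k$, with $0<k<n$, that also satisfies \eqref{eq:almost}.

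The matrix $\bigwedge^k(g_1^{-1}Ng_1)$ has rank one and norm at least $q^{-O(1)}$. Write its entries as $w^*_Jw_{J'}$, where $J,J'$ are $k$-element subsets of $\{1,\dots,n\}$. We may take $w$ to be a nonzero exterior product of $k$ rows of $Ng_1$. These rows lie in the lattice $x_1$. Thus $\|w\|\le q^{O(1)}$ and $\|w^*\|\ge q^{-O(1)}$.

As a derivation, $P$ acts on the $J$-th coordinate of $\bigwedge^k\R^n$ by the scalar
\[
\pi_J=|J\cap\Sigma|-k|\Sigma|/n.
\]
Since $n$ is prime, $|\pi_J|\ge1/n$. By \eqref{eq:almost} for $N$, we have $|w_J^*w_{J'}(\pi_J-\pi_{J'})|\le q^{O(1)-M}$. Choose $J$ with $|w^*_J|=\|w^*\|$. Then $|w_{J'}|\le q^{O(1)-M}$ whenever $\pi_{J'}\ne\pi_J$.

Now apply $\exp(\tau P)\in A$, where $\tau=\pm O(1)\log q$ is chosen so that the coordinates of $w$ with $\pi_{J'}=\pi_J$ become smaller than $q^{-1}$. If $M$ is large, the other coordinates also remain smaller than $q^{-1}$. So $x_1\exp(\tau P)$ has a sublattice of rank $k$ and covolume $O(q^{-1})$. By Minkowski's theorem its height is $\gg q^{1/k}$. This is impossible, because it lies in $\supp\mu$.

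\vspace{0.5em}\noindent
\textbf{Part 3: Conclusion.}
Fix $\beta\in\mathcal B\setminus\{1\}$. The field $F=\Q[\beta]$ is its own centralizer in $M_n(\Q)$. Suppose that some $\beta'\in\mathcal B$ does not lie in $F$. Then the common centralizer of $\beta$ and $\beta'$ is a proper subfield of $F$, hence is $\Q$. So the map $Y\mapsto([Y,\beta],[Y,\beta'])$ is injective on matrices of trace zero. It is given by an integral matrix of norm at most $q^{O(1)}$. By Cramer's rule,
\[
\|Y\|\le q^{O(1)}\big(\|[Y,\beta]\|+\|[Y,\beta']\|\big)
\]
for all real $Y$ of trace zero. For $Y=g_1Pg_1^{-1}$ and large $M$, this contradicts \eqref{eq:almost}.

Thus $\mathcal B$ consists of units of $F$ whose conjugates have absolute value at most $q^{O(1)}$. A unit cube in the logarithmic embedding contains $O_n(1)$ units, because their ratios are algebraic integers of bounded degree with bounded conjugates. Therefore $|\mathcal B|\ll(\log q)^{n}$, which contradicts Part 1.
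\end{proof}

\section{Minkowski's bound for ideal class monoids}\label{sec:main}
We now deduce Theorems \ref{thm:A} and \ref{thm:B}. In both proofs we choose one lattice $I$ in each class counted in the theorem. We write $V$ for the total volume of the orbits $x_IA$, and $\mu$ for the volume measure on their union divided by $V$. We fix $\lambda'\in(\lambda,n-2)$ and apply Sections \ref{sec:exponents} and \ref{sec:classification} with $\lambda'$ in place of $\lambda$.

\subsection{All orders of prime degree}
\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that $V\ge X^\varepsilon$ along a sequence $X\to\infty$, and put $q=X^{1/\log\log X}$. By \eqref{eq:height}, the sequence $(\mu,q)$ is low. We first show that
\begin{equation}\label{eq:separation}
\mu(xB(L\one))\ll1/V\qquad\text{if }x\in\supp\mu\text{ and }q^L\ge X^2.
\end{equation}
Write $x=\Gamma g$ as in \eqref{eq:reduction}, and suppose that $xp\in\supp\mu$ with $p\in B(L\one)$. By Minkowski's second theorem, each of the two multiplier rings contains an irrational element whose conjugates are $O(X^{1/2})$. Since $n$ is prime, these conjugates are distinct. We obtain diagonal matrices $\Lambda,\Lambda'$, each with distinct entries of size $O(X^{1/2})$, such that $g\Lambda g^{-1}$ and $gp\Lambda'p^{-1}g^{-1}$ are integral.

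Their commutator is integral and has norm $O(H^{2n}Xq^{-L})<1$, so it vanishes. Hence $p\Lambda'p^{-1}$ is diagonal and $p$ is a monomial matrix. Since $p\in B(L\one)$, it is a bounded diagonal matrix. This proves \eqref{eq:separation}.

For positive integers $L,L'$, we have $(L+L')t^*=Lt^*\vee(L't^*-L\partial s^*)$, and both terms on the right are at least $-L\partial s^*$. Lemma \ref{lem:entropy} therefore gives
\[
h((L+L')t^*)\le h(Lt^*)+h(L't^*)+o(1),
\]
uniformly in $L$ and $L'$. Fix $L$ and put $k=\lceil2\log_qX/L\rceil$, which tends to infinity. Using $2t^*+\partial s^*\ge\one$ and \eqref{eq:separation}, we get
\[
2k\big(h(Lt^*)+o(1)\big)\ge h(2kLt^*)\ge h(kL\one)\ge\varepsilon\log_qX-o(1).
\]
Hence $\E\,\mathbf d(Lt^*)\ge\varepsilon L/4$ for every $L$. By Proposition \ref{prop:linear}, the sequence has a nonzero exponent. This contradicts Proposition \ref{prop:disconnected}.
\end{proof}

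\subsection{A single order of arbitrary degree}
We need a bound for the coefficients of $J_R(s)$ that is uniform in $R$.

\begin{lemma}\label{lem:yun}
Let $R$ be a maximal or monogenic order of degree $n$, and let $\eta=1/(n2^{n+1})$. The number of $R$-submodules of $R^\vee$ of index $k$ is $O_n(k^{1-\eta})$.
\end{lemma}

\begin{proof}
For a maximal order this follows from the divisor bound. Let $R=\Z[x]/(f)$, so that $R^\vee\cong R$. The count is multiplicative in $k$. It therefore suffices to bound it by $(l+1)^n2^{n^2}p^{l(1-2\eta)}$ when $k=p^l$ is a prime power.

Let $\fb\ni f$ be an ideal of index $p^l$ in $\Z_p[x]$, and let $\fb_i$ be the set of its elements of degree less than $i$. Then $\fb_{i+1}=\fb_i+\Z_pf_i$, where $f_i$ has degree $i$ and leading coefficient $p^{a_i}$. We may take $f_n=f$. We have $a_0\ge\dots\ge a_n=0$ and $\sum a_i=l$. There are at most $(l+1)^n$ such sequences. Fix one, and put $e_i=a_{i-1}-a_i$.

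Since $xf_{i-1}\in\fb$, there are $c_{ij}\in\Z_p$ with
\[
p^{e_i}f_i=xf_{i-1}+\sum_{j<i}c_{ij}f_j\qquad(1\le i\le n).
\]
Given $f_0,\dots,f_{i-1}$, the module $\fb_{i+1}$ is determined by the $i$ numbers $c_{ij}$ modulo $p^{e_i}$. The monic polynomials $g_i=p^{-a_i}f_i$ satisfy
\[
g_i=xg_{i-1}+\sum_{j<i}c_{ij}p^{a_j-a_{i-1}}g_j.
\]
By induction they are integral, and $g_{i'}\in(g_i,p^{e_i})$ for $i'\ge i$. In particular, $g_i$ divides $f$ modulo $p^{e_i}$.

It follows that the sum of the roots of $g_i$ is a zero modulo $p^{e_i}$ of a monic polynomial of degree $\binom ni\le2^n$ that depends only on $f$ and $i$. This is the polynomial whose roots are the sums of $i$ roots of $f$. A monic polynomial of degree $d$ has at most $d\,p^{e(1-1/d)}$ zeros modulo $p^e$, since each lies within $p^{-e/d}$ of a root in $\overline\Q_p$.

The sum of the roots of $g_i$ determines $c_{i,i-1}$. So there are at most $2^np^{ie_i-e_i/2^n}$ choices at the $i$-th step. Finally, $\sum ie_i=l$ and $\sum e_i=a_0\ge l/n$.
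\end{proof}

\begin{lemma}\label{lem:tube}
Let $R$ be as in Theorem \ref{thm:B}, and let $D=D_R\to\infty$. Let $x\in\cX$ satisfy $\hgt(x)\le\log D$, let $\Sigma$ be proper and nonempty, and suppose that $\tau=q^{-L}$ lies in $[D^{-1/(n(n-1))},1]$. Then the orbits $x_IA$, for $[I]\in\ICM(R)$, meet $xB(Lt^\Sigma)$ in a set of total volume at most
\[
D^{1/2+o(1)}\tau^{\eta/8},
\]
where the term $o(1)$ depends only on $D$ and $n$.
\end{lemma}

\begin{proof}
Write $x=\Gamma g$ as in \eqref{eq:reduction}, and let $y=xp$ lie on one of the orbits, with $p\in B(Lt^\Sigma)$. Let $v$ be the first row of $gp$ and let $w$ be the first column of $(gp)^{-1}$. Both have norm $\ll(\log D)^n$. The vector $v$ lies in $y$, and $w$ lies in the dual lattice. Hence there are a fractional ideal $\fa\ni1$ and an element $\alpha\in\fa^\vee\subset R^\vee$ such that
\[
y=\iota(\fa)\diag(v),\qquad\iota_i(\alpha)=v_iw_i.
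\]
Comparing covolumes, we find that
\[
k=[R^\vee:\fa^\vee]=[\fa:R]=\sqrt D\prod_i|v_i|\le D^{1/2+o(1)}.
\]
Since $k\ge1$, we have $\log|v_i|=O(\log D)$. Each $\fa$ therefore accounts for a volume $O((\log D)^{n-1})$, and it suffices to count the modules $\fa^\vee$.

We first count the elements $\alpha$. They satisfy $\Tr\alpha=1$ and $\|\iota(\alpha)\|\le D^{o(1)}$. The matrix $p$ commutes with $\sum_{i\in\Sigma}E_{ii}$ up to $O(\tau)$. So $\sum_{i\in\Sigma}\iota_i(\alpha)$ lies in an interval of length $\tau D^{o(1)}$ that is independent of $y$.

The trace-zero sublattice of $R^\vee$ is dual to the orthogonal projection of $\iota(R)$ to $\fh$, so it has covolume $\asymp D^{-1/2}$. Every $\xi\in R\setminus\Z$ generates the field, and thus $D\le\prod_{i<j}|\iota_i(\xi)-\iota_j(\xi)|^2$. Hence every nonzero vector of this projection has length $\gg D^{1/(n(n-1))}$. By Minkowski's theorems, the dual lattice has a basis of vectors of length $\ll D^{-1/(n(n-1))}\le\tau$. Comparing volumes, we conclude that there are at most $D^{1/2+o(1)}\tau$ elements $\alpha$.

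Write $k=k_1k_2$, where $k_1$ is composed of primes dividing $D$ and $k_2$ is prime to $D$. The order $R$ is maximal at primes not dividing $D$. Put $Y=\tau^{-1/4}$. By Lemma \ref{lem:yun} and the divisor bound, the number of modules with $k_1>Y$ is at most
\[
\sum_{k_1>Y}k_1^{1-\eta}\,\frac{D^{1/2+o(1)}}{k_1}\le D^{1/2+o(1)}Y^{-\eta/2},
\]
because $\sum_{k_1}k_1^{-\eta/2}=D^{o(1)}$.

For a given $\alpha$, we have $[R^\vee:R\alpha]\le D^{1+o(1)}$. By the same two bounds, $\alpha$ lies in at most $Y^2D^{o(1)}$ modules with $k_1\le Y$. These contribute at most $D^{1/2+o(1)}\tau^{1/2}$ in total, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
If no $c>0$ works, there is a sequence of orders with $D\to\infty$ and $V\ge D^{1/2-o(1)}$. By \eqref{eq:height} and Lemma \ref{lem:tube}, there is a sequence $\epsilon\to0$ such that
\[
\mu(xB(Lt^\Sigma))\le D^\epsilon q^{-L\eta/8}\qquad(x\in\supp\mu)
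\]
for every proper nonempty $\Sigma$, whenever $1\le q^L\le D^{1/(n(n-1))}$. We may assume that $\epsilon\ge1/\log\log D$.

Put $q=D^{\sqrt\epsilon}$. By \eqref{eq:height}, the sequence $(\mu,q)$ is low. For each fixed $L$ the displayed bound eventually applies, and $D^\epsilon=q^{o(1)}$. Therefore $\mathbf d(Lt^\Sigma)\ge L\eta/8$ almost surely. By Proposition \ref{prop:linear}, every exponent of the sequence is connected. This contradicts Proposition \ref{prop:connected}.
\end{proof}

\begin{thebibliography}{ELMV2}

\bibitem[AM]{AM} J. S. Athreya and G. A. Margulis, \emph{Logarithm laws for unipotent flows, I}, J. Mod. Dyn. 3 (2009), 359--378.

\bibitem[Bad]{Bad} D. Badziahin, \emph{On multiplicatively badly approximable numbers}, Mathematika 59 (2013), 31--55.

\bibitem[Bou]{Bou} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010), 193--236.

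\bibitem[BLMV]{BLMV} J. Bourgain, E. Lindenstrauss, Ph. Michel and A. Venkatesh, \emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam. Systems 29 (2009), 1705--1722.

\bibitem[CHL]{CHL} S. Cho, J. Hong and Y. Lee, \emph{Ideal class monoids of cubic orders}, arXiv:2607.07063.

\bibitem[DE1]{DE1} T. Deng and M. Espinosa, \emph{Beyond Endoscopy for $\mathrm{GL}(3,\Q)$: Isolation of the residual spectrum via Poisson summation}, arXiv:2603.21506.

\bibitem[DE2]{DE2} T. Deng and M. Espinosa, \emph{Yun's zeta function and the overorder zeta function for Gorenstein cubic orders}, arXiv:2608.22431.

\bibitem[EK]{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003), 1184--1221.

\bibitem[EKL]{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. 164 (2006), 513--560.

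\bibitem[EL]{EL} M. Einsiedler and E. Lindenstrauss, \emph{Rigidity of non-maximal torus actions, unipotent quantitative recurrence, and Diophantine approximations}, preprint, 2023.

\bibitem[ELMV1]{ELMV1} M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits on homogeneous spaces}, Duke Math. J. 148 (2009), 119--174. Numbering as in arXiv:math/0607815.

\bibitem[ELMV2]{ELMV2} M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. 173 (2011), 815--885.

\bibitem[He]{He} W. He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. 7 (2020), 271--317.

\bibitem[KS]{KS} A. Katok and R. Spatzier, \emph{Invariant measures for higher-rank hyperbolic abelian actions}, Ergodic Theory Dynam. Systems 16 (1996), 751--778.

\bibitem[KM]{KM} D. Kleinbock and G. A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996), 141--172.

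\bibitem[Lee]{Lee} Y. Lee, \emph{Beyond Endoscopy for $\mathrm{GL}_3(\Q)$: Functional equation for the $L$-function of a cubic order}, arXiv:2607.03083.

\bibitem[OAI]{OAI} OpenAI, \emph{Equidistribution of primitive quartic torus packets for arbitrary orders}, preprint, 2026, github.com/openai/math.

\bibitem[Yun]{Yun} Z. Yun, \emph{Orbital integrals and Dedekind zeta functions}, in The legacy of Srinivasa Ramanujan, Ramanujan Math. Soc. Lect. Notes Ser. 20 (2013), 399--420.

\end{thebibliography}

\end{document}
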